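\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,geometry,hyperref}

\newcommand{\knf}{K^{\mathrm{inv}}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\TC}{\mathrm{TC}}
\newcommand{\THH}{\mathrm{THH}}
\newcommand{\Perf}{\mathrm{Perf}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fu}{\mathfrak{u}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\End}{End}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}[definition]{Example}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
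\newtheorem{corollary}[definition]{Corollary}
\newtheorem{cons}[definition]{Construction}
\newtheorem{remark}[definition]{Remark}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}

\begin{document}

\title{$K$-theory and topological cyclic homology of noncommutative henselian pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $I$ be a henselian ideal in an associative ring. We prove that if $I$ satisfies a polynomial identity, then the cyclotomic trace from relative $K$-theory to relative topological cyclic homology is an equivalence with finite coefficients. This extends the rigidity theorem of Clausen--Mathew--Morrow, and it applies in particular to every finite algebra over a commutative henselian pair. We also show by an example that the polynomial identity cannot be omitted.

As consequences we obtain continuity of $K$-theory for finite algebras over complete noetherian rings which are $F$-finite modulo $p$, and equivariant rigidity with no condition on the order of the group. The proof rests on a norm principle for the fiber of the cyclotomic trace.
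\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Rigidity results}
Let $A$ be an associative ring and $I\subset A$ a two-sided ideal. This paper asks when the relative $K$-theory of $(A,I)$ with finite coefficients is computed by the cyclotomic trace $K\to\TC$. Following \cite{CMM}, we write $\knf(A)$ for the fiber of the trace on connective $K$-theory. The question is then whether $\knf(A)/n\to\knf(A/I)/n$ is an equivalence. Two general answers are known.

\begin{theorem}[Dundas--Goodwillie--McCarthy \cite{DGM}]\label{DGM}
If $I$ is nilpotent, then $\knf(A)\to\knf(A/I)$ is an equivalence.
\end{theorem}

\begin{theorem}[Clausen--Mathew--Morrow {\cite[Thm.~A]{CMM}}]\label{CMM}
If $A$ is commutative and $(A,I)$ is a henselian pair, then $\knf(A)/n\to\knf(A/I)/n$ is an equivalence for every $n\geq1$.
\end{theorem}

When $n$ is invertible in $A$, the spectrum $\TC(A)/n$ vanishes, and Theorem~\ref{CMM} is the rigidity theorem of Gabber \cite{Gabber}, which builds on work of Suslin \cite{Suslin1,Suslin2} and Gillet--Thomason \cite{GT}.

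Neither theorem contains the other, and between them lie rings as basic as the orders over $k[[x,y]]$. Some such rings have been treated. Suslin--Yufryakov \cite{SY} considered division algebras over local fields, Hesselholt--Madsen \cite{HM} finite algebras over the Witt vectors of a perfect field, and Hazrat \cite{Hazrat} the group $SK_1$ of Azumaya algebras over henselian pairs. See also \cite{Matsukawa} for recent work on twisted $K$-theory of higher local fields. The closest result that we know is due to Naumann--Ravi \cite{NR}. They extend Theorem~\ref{CMM} to twisted group rings $R\rtimes G$, provided that $|G|$ is invertible in $R$ and prime to $n$.

To state a common generalization we need a notion of henselian pair for associative rings. We use the lifting of idempotents, a point of view which goes back to Azumaya \cite{Azumaya}.

\begin{definition}\label{def:hens}
The pair $(A,I)$ is \emph{henselian} if $I$ lies in the Jacobson radical of $A$ and the following holds for all $r\geq1$. For every $e\in M_r(A)$ with $e^2-e\in M_r(I)$, there is an idempotent $e'\in M_r(A)$ which commutes with $e$ and satisfies $e'-e\in M_r(I)$.
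\end{definition}

For commutative $A$ this is the usual notion (Remark~\ref{rem:comm}). It holds whenever $A$ is $I$-adically complete. Recall that a possibly nonunital ring \emph{satisfies a polynomial identity}, or \emph{is PI}, if it satisfies a multilinear identity with integer coefficients, one of which is $1$. Commutative rings, nilpotent rings, and finite algebras over commutative rings are PI. Our main result is the following.

\begin{thm}\label{thmA}
Let $(A,I)$ be a henselian pair of associative rings, and suppose that $I$ satisfies a polynomial identity. Then $\knf(A)/n\to\knf(A/I)/n$ is an equivalence for every $n\geq1$.
\end{thm}

Theorem~\ref{thmA} contains Theorem~\ref{CMM} and the finite coefficient form of Theorem~\ref{DGM}, both of which are used in its proof. One would like to remove the polynomial identity. We show that this is impossible, even in characteristic zero.

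\begin{thm}[Failure of rigidity in general]\label{thmB}
There is a henselian pair $(A,I)$ of $\Q$-algebras with $A/I=\Q$ and $\bigcap_jI^j=0$ such that, for every prime $\ell$, the map $K_2(A;\Z/\ell)\to K_2(\Q;\Z/\ell)$ is not injective.
\end{thm}

The ring in Theorem~\ref{thmB} is not $I$-adically complete. We have not been able to decide whether rigidity holds for complete rings without a polynomial identity, such as $\Q\langle\!\langle x,y\rangle\!\rangle$.

\subsection{Consequences}
The central case of Theorem~\ref{thmA} is that of finite algebras. It includes all orders, Azumaya algebras, and group rings of finite groups, with no flatness or tameness assumption.

\begin{thm}[Rigidity for finite algebras]\label{thmC}
Let $(R,I)$ be a commutative henselian pair, and let $A$ be an associative $R$-algebra which is a filtered union of subalgebras finite as $R$-modules. Then $\knf(A)/n\to\knf(A/IA)/n$ is an equivalence for every $n\geq1$. In particular, if $n\in R^\times$ then $K(A)/n\simeq K(A/IA)/n$.
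\end{thm}

From this we deduce a noncommutative form of the continuity theorem \cite[Thm.~5.5]{CMM}, and we remove both conditions on $|G|$ from the theorem of Naumann--Ravi.

\begin{thm}[Continuity]\label{thmD}
Let $R$ be a commutative noetherian ring, complete along an ideal $I$, such that the Frobenius of $R/p$ is finite. For every finite $R$-algebra $A$, the map $K(A)\to\varprojlim_sK(A/I^sA)$ is a $p$-adic equivalence.
\end{thm}

\begin{thm}[Equivariant rigidity]\label{thmE}
Let a finite group $G$ act on a commutative henselian pair $(R,I)$. Then $\knf(R\rtimes G)/n\to\knf((R/I)\rtimes G)/n$ is an equivalence for every $n\geq1$.
\end{thm}

There is a version for linearly reductive groups as well (Corollary~\ref{reductive}).

The proof of Theorem~\ref{thmA} runs as follows. As in \cite{Gabber,CMM}, we consider the lowest homotopy group in which rigidity might fail, which by excision is a right exact functor of the ideal. The structure theory of PI rings reduces us to an ideal $bA$, where $A$ is finite over its center $Z$ and $b\in Z$. We can arrange that $A[1/b]$ is split by a finite extension $Z'$ of $Z$. Over $Z'$ the commutative theorem applies, but the usual transfer argument only gives information away from the degree of $Z'$.

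We get around this with a norm principle (Theorem~\ref{norm}), which shows that every class under consideration is a transfer from $Z'$. It is a variant of Suslin's rigidity argument. That argument uses that multiplication by an invertible integer is surjective on the points of a Jacobian near the origin; we use the same property of the norm map. Since $\knf/p$ is not $\mathbb{A}^1$-invariant, we also need a reciprocity law with modulus (Proposition~\ref{reciprocity}).

\subsection*{Conventions}
Rings are associative and unital unless called nonunital, and ideals are two-sided. An algebra is \emph{finite} if it is finitely generated as a module. We write $K$ and $\KK$ for connective and nonconnective $K$-theory, and $\KK^{\mathrm{inv}}$ for the fiber of $\KK\to\TC$. Relative theories such as $K(A,I)$ are defined as fibers. For a commutative ring $Z$, we write $Z\{t_1,\dots,t_r\}$ for the henselization of $Z[t_1,\dots,t_r]$ along $(t_1,\dots,t_r)$.

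We freely use the standard facts on commutative henselian pairs \cite[Tag 09XD]{Stacks}. In particular, the property depends only on the radical of the ideal, and it passes to subideals and to finite algebras. It suffices to prove our theorems when $n$ is a prime, and we fix a prime $p$ until Section~\ref{sec:counter}.

\section{Henselian rings and pairs}

In this section we collect the formal properties of henselian ideals and of their relative theory $\knf$.

\subsection{Noncommutative henselian pairs}

\begin{example}\label{examples}
The following pairs are henselian.
\begin{enumerate}
\item A pair $(A,I)$ such that $A$ is $I$-adically complete or $I$ is locally nilpotent. Given $e$ as in Definition~\ref{def:hens}, the map $\Z[T]\to M_r(A)$ sending $T$ to $e$ extends to the $(T^2-T)$-adic completion of $\Z[T]$. This completion contains an idempotent congruent to $T$.
\item The pair $(A,IA)$, where $A$ is a finite algebra over a commutative ring $R$ and $(R,I)$ is henselian in the usual sense. The ideal $IA$ lies in the Jacobson radical by Nakayama's lemma. Given $e$, put $q=e^2-e$ and $C=R[e]\subset M_r(A)$. By the Cayley--Hamilton theorem, $C$ is finite over $R$ and a power of $q$ lies in $IC$. Hence $(C,qC)$ is henselian in the usual sense, and $e'$ can be found in $C$.
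\end{enumerate}
\end{example}

We will need a weaker condition which passes to ideals and quotients. For a nonunital ring $I$, let $I^+=\Z\ltimes I$ be its unitalization. We call $I$ \emph{radical} if $1+I\subset(I^+)^\times$. This property passes to ideals, quotients, extensions, and matrix rings.

\begin{definition}
A nonunital ring $I$ is \emph{weakly henselian} if it is radical and, for all $r\geq1$ and $a\in M_r(I)$, the equation $x^2+x=a$ has a solution $x\in M_r(I)$.
\end{definition}

\begin{lemma}\label{weak}
\begin{enumerate}
\item Ideals and quotients of weakly henselian rings are weakly henselian.
\item If $(A,I)$ is a henselian pair, then $I$ is weakly henselian and $K_0(A)\cong K_0(A/I)$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (1) the case of quotients is clear. The case of ideals follows from $x=a(1+x)^{-1}$.

In (2), the map on $K_0$ is injective because $I$ is radical, and surjective because idempotent matrices lift. Given $a\in M_r(I)$, put $e=\left(\begin{smallmatrix}0&a\\1&1\end{smallmatrix}\right)\in M_{2r}(A)$. Then $e^2-e=\diag(a,a)$, so we may choose $e'$. The projection from the image of $e'$ to the second summand of $A^r\oplus A^r$ is an isomorphism modulo $I$, hence an isomorphism. Thus the image of $e'$ is $\{(xy,y):y\in A^r\}$ for some $x\in M_r(I)$. It is stable under $e$, and this says that $a=x(x+1)$.
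\end{proof}

\begin{lemma}\label{center}
Let $A$ be a ring which is finite over its center $Z$, and let $\fb\subset Z$ be an ideal such that $\fb A$ is weakly henselian. Then $(Z,\fb)$ is henselian in the usual sense.
\end{lemma}
\begin{proof}
The inverse of a central unit is central, so $\fb$ lies in the Jacobson radical of $Z$. It remains to lift idempotents from $B/\fb B$ to $B=Z[T]/(f)$, for $f$ monic of degree $r\geq1$. Indeed, if $f\equiv T^{r-1}(T-1)$ modulo $\fb$, this splits off a factor of $B$ of rank one and so gives a root of $f$ in $1+\fb$. That is one of the standard criteria \cite[Tag 09XI]{Stacks}.

Embed $B\subset M_r(Z)\subset M_r(A)$ by the regular representation. Let $e\in B$ with $q=e^2-e\in\fb B$, and put $a=-q(1+4q)^{-1}\in\fb B$. Choose $x\in M_r(\fb A)$ with $x^2-x=a$.

The endomorphism $w\mapsto w-xw-wx$ of the finite $Z$-module $M_r(A)$ is the identity modulo $\fb$. It is therefore surjective, and hence bijective. If $y\in M_r(A)$ commutes with $a$, then this endomorphism kills $[y,x]$, so $y$ commutes with $x$. In particular $x$ commutes with the scalar matrices $A$ and with $B$. The elements of $M_r(A)$ with this property are those of $\End_B(B)=B$. Thus $x$ and $(x-1)^{-1}$ lie in $B$, and $x=a(x-1)^{-1}\in\fb B$. Now $e'=e+(1-2e)x$ satisfies $e'^2-e'=q+(1+4q)(x^2-x)=0$.
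\end{proof}

\begin{remark}\label{rem:comm}
For commutative pairs, Example~\ref{examples}(2) and Lemmas~\ref{weak} and~\ref{center} show that Definition~\ref{def:hens} agrees with the usual definition.
\end{remark}

\subsection{The relative theory}
For a radical nonunital ring $I$ we put
\[F(I)=\knf(I^+,I)/p.\]
We will use two properties of $\TC/p$ on associative rings: it is $(-1)$-connective, and it commutes with filtered colimits \cite[Lem.~2.5, Cor.~2.15]{CMM}.

\begin{proposition}\label{formal}
Let $I$ be a radical nonunital ring.
\begin{enumerate}
\item The functor $F$ commutes with filtered colimits, and $\pi_iF(I)=0$ for $i<-2$. If $I$ is locally nilpotent, then $F(I)=0$.
\item If $I$ is an ideal of a ring $A$ and $K_0(A)\to K_0(A/I)$ is surjective, then the natural map $F(I)\to\knf(A,I)/p$ is an equivalence.
\item For each ideal $J\subset I$ there is a fiber sequence $F(J)\to F(I)\to F(I/J)$.
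\item If a subring $J\subset I$ contains a power of $I$, then $F(J)\simeq F(I)$.
\item We have $F(M_r(I))\simeq F(I)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Part (1) follows from the two properties just recalled and Theorem~\ref{DGM}.

In (2), the map $K_1(A)\to K_1(A/I)$ is surjective and $K_0(A)\to K_0(A/I)$ is bijective. So $K(A,I)=\tau_{\geq1}\KK(A,I)$, and there is a fiber sequence
\[\knf(A,I)\to\KK^{\mathrm{inv}}(A,I)\to\tau_{\leq0}\KK(A,I).\]
The same holds for $(I^+,I)$. The map $(I^+,I)\to(A,I)$ induces an equivalence on the middle term by \cite[Cor.~3.6]{LT}, and on the last term by \cite[Thm.~XII.8.3]{Bass}.

Part (3) follows from (2) for the pair $(I^+,J)$, since $K_0((I/J)^+)=\Z$. For (4), note that $J$ is radical, and compare both rings with their common ideal $I^k$ using (1) and (3). Part (5) follows from (2) for $(M_r(I^+),M_r(I))$ and Morita invariance.
\end{proof}

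\section{A norm principle}

Throughout this section we fix a commutative noetherian ring $Z$, an associative $Z$-algebra $A$, and an integer $d$. For a commutative $Z$-algebra $S$, we write $A_S=A\otimes_ZS$ and
\[E(S)=\pi_d\bigl(\knf(A_S)/p\bigr).\]
Our aim is to show that certain classes in $E(Z\{c\})$ are transfers from a given finite extension of $Z$, which may be ramified and may have degree divisible by $p$.

\subsection{Transfers and reciprocity}

\begin{cons}\label{pairing}
Let $B$ and $S$ be commutative $Z$-algebras, let $\alpha\in E(B)$, and let $N$ be a $B_S$-module which is finite projective over $S$. The $(A_B,A_S)$-bimodule $A\otimes_ZN$ is finite projective over $A_S$, so it defines an exact functor $\Perf(A_B)\to\Perf(A_S)$. We denote the image of $\alpha$ by
\[\langle\alpha,N\rangle\in E(S).\]
This class is compatible with base change in $S$. By the additivity theorems for $K$ and $\TC$, it is additive on short exact sequences in $N$.

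If $S'$ is a finite projective $S$-algebra, restriction of scalars gives a transfer $\tr\colon E(S')\to E(S)$. For a $B_{S'}$-module $N$ which is finite projective over $S'$, the transfer carries the pairing over $S'$ to the pairing over $S$.
\end{cons}

We will use the following observation several times. Let $\varphi$ be an endomorphism of a finite projective $S[u]$-module whose determinant is a monic polynomial. Then $\varphi$ is injective after every base change in $S$, so its cokernel is flat over $S$. The cokernel is also finitely presented over $S[u]/(\det\varphi)$. Hence it is finite projective over $S$, and its rank is $\deg\det\varphi$, as one checks over a field.

The next result says that every class on a curve has a modulus, in the spirit of \cite{KSY}. For the affine line it is close to the continuity of the Witt vector action on $NK_*$ \cite{Weibel}. The proof uses the dilation trick of Quillen \cite{Quillen}.

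\begin{proposition}[Reciprocity]\label{reciprocity}
Let $B$ be a commutative $Z[u]$-algebra which is finite projective of rank $m$. Let $\beta_1,\dots,\beta_s\in B$ and $\alpha\in E(B)$. Then there is an integer $\mu\geq1$ with the following property. Let $S$ be a flat commutative $Z$-algebra, let $k\geq\mu$, and let
\[f=u^k+\textstyle\sum_jh_j\beta_j\in B_S,\qquad h_j\in S[u],\quad\deg h_j<k-\mu.\]
Then $B_S/f$ is finite projective of rank $mk$ over $S$, and $\langle\alpha,B_S/f\rangle=\langle\alpha,B_S/u^k\rangle$.
\end{proposition}

\begin{proof}
\emph{Step 1: passage to a localizing invariant.} If $d\geq0$, then $E(S)\to\pi_d(\KK^{\mathrm{inv}}(A_S)/p)$ is injective for all $S$, because $(\tau_{<0}\KK)/p$ has no homotopy in positive degrees. If $d<0$, then $\pi_{d+1}(\TC(A_S)/p)\to E(S)$ is surjective for all $S$. Both maps respect Construction~\ref{pairing}. So we may replace $E$ by a homotopy group of $\mathbb{T}$, where $\mathbb{T}$ is $\KK^{\mathrm{inv}}/p$ or $\TC/p$.

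In either case $\mathbb{T}$ is a localizing invariant \cite{TT,BM}, it is a module over $\KK$ \cite{BGT}, and it commutes with filtered colimits of rings. For a flat $Z$-scheme $X$, put
\[T_i(X)=\pi_i\mathbb{T}\bigl(\Perf(A)\otimes_{\Perf(Z)}\Perf(X)\bigr),\]
and similarly with supports. We now have $\alpha\in T_i(B)$ for some $i$.

\emph{Step 2: the residue map.} Put $v=u^{-1}$. Let $S(u)$ be the localization of $S[u]$ at the monic polynomials, and let $S[v]_0$ be the localization of $S[v]$ at $1+vS[v]$. Then $S(u)=S[v]_0[1/v]$. A perfect complex over $S[u]$ which vanishes over $S(u)$ is perfect over $S$. So the boundary map for $S[u]\to S(u)$, followed by restriction of scalars, gives a map
\[\res\colon T_{i+1}(S(u))\to T_i(S).\]
It has two properties.
\begin{enumerate}
\item[(a)] It kills the image of $T_{i+1}(S[v]_0)$. Indeed, a class in this group comes from $\mathbb{P}^1_S\setminus V$, where $V\subset\mathbb{A}^1_S$ is the zero locus of a monic polynomial. Its boundary in $T_i(\mathbb{P}^1_S\text{ on }V)$ dies in $T_i(\mathbb{P}^1_S)$, and the pushforward to $T_i(S)$ factors through $T_i(\mathbb{P}^1_S)$.
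\item[(b)] Suppose that $f\in B_S$ has monic norm in $S[u]$, so that it defines a class $\{f\}$ in $K_1$ of $B\otimes_{Z[u]}S(u)$. Then
\[\res\tr(\{f\}\cdot\alpha)=\pm\langle\alpha,B_S/f\rangle,\]
where $\tr$ is the transfer to $S(u)$ and the sign does not depend on $f$. Indeed, boundary maps commute with transfers and with multiplication by $\alpha$, and the boundary of $\{f\}$ is the class of $B_S/f$.
\end{enumerate}

\emph{Step 3: the universal symbol.} Let $x_1,\dots,x_s$ be variables. For $\mu\geq1$, let $P_\mu$ be the localization of $Z[v][x_1/v^\mu,\dots,x_s/v^\mu]$ at the elements congruent to $1$ modulo the $x_j/v^\mu$. Put $g=1+\sum_jx_j\beta_j$. Its norm $\nu\in Z[u][x_1,\dots,x_s]$ is congruent to $1$ modulo the $x_j$. So for large $\mu$ we have
\begin{equation}\label{nu}
\nu\in1+(x_1/v^\mu,\dots,x_s/v^\mu)\,Z[v][x_1/v^\mu,\dots,x_s/v^\mu].
\end{equation}
For such $\mu$, the element $g$ is a unit of $B\otimes_{Z[u]}P_\mu[1/v]$, and we obtain compatible classes
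\[\gamma_\mu=\tr(\{g\}\cdot\alpha)\in T_{i+1}(P_\mu[1/v]).\]
They vanish when the $x_j$ are set to zero.

Let $P_\infty=\varinjlim P_\mu$. Then $P_\infty=Z[v]\oplus\mathfrak{n}$, where $\mathfrak{n}$ is an ideal on which $v$ acts invertibly. The flat map $Z[v]\to P_\infty$ is an isomorphism modulo every power of $v$. It therefore induces an equivalence on perfect complexes supported on $v=0$ \cite[Thm.~2.6.3]{TT}. It follows that
\[\ker\bigl(T_{i+1}(P_\infty)\to T_{i+1}(Z[v])\bigr)\cong\ker\bigl(T_{i+1}(P_\infty[1/v])\to T_{i+1}(Z[v^{\pm1}])\bigr).\]
Thus the image of $\gamma_\mu$ in $T_{i+1}(P_\infty[1/v])$ lifts to $T_{i+1}(P_\infty)$. Since $T_{i+1}$ commutes with filtered colimits, we can fix $\mu$ so large that \eqref{nu} holds and $\gamma_\mu$ lifts to $T_{i+1}(P_\mu)$.

\emph{Step 4: specialization.} Let $f$ be as in the statement. We have $h_j/u^{k-\mu}\in vS[v]$. So there is a map $P_\mu\to S[v]_0$ of $Z[v]$-algebras with $x_j\mapsto h_j/u^k$, and it carries $g$ to $f/u^k$. By \eqref{nu}, the norm of $f$ lies in $u^{mk}(1+vS[v])$, so it is monic of degree $mk$. This proves the assertion about $B_S/f$. By Step 3, the class $\tr(\{f/u^k\}\cdot\alpha)$ comes from $T_{i+1}(S[v]_0)$. Now apply (a), and then (b) to $f$ and to $u^k$.
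\end{proof}

\subsection{\'Etale neighborhoods of the zero section}
To apply Proposition~\ref{reciprocity}, we need curves which are finite over the affine line. We obtain them by a familiar contraction argument, cf.~\cite[Sec.~6.7]{BLR}.

\begin{lemma}\label{curve}
Let $C$ be an affine \'etale $Z[t]$-scheme such that $D=\{t=0\}\subset C$ maps isomorphically to $\Spec Z$. Then there are an affine open neighborhood $\Spec B\subset C$ of $D$, an integer $m\geq1$, and an element $u\in B$ such that $uB=t^mB$ and $B$ is finite projective of rank $m$ over $Z[u]$.
\end{lemma}
\begin{proof}
Embed $C$ as an open subscheme of a projective $Z$-scheme $\overline C$. Then $D$ is an effective Cartier divisor on $\overline C$. Since $D$ is affine, the maps $H^1(\mathcal{O}((j-1)D))\to H^1(\mathcal{O}(jD))$ are surjective. These are finite $Z$-modules, so the maps are bijective for $j\gg0$. Hence for some $j\geq1$ there is a section $g$ of $\mathcal{O}(jD)$ which restricts to the generator $t^{-j}$ of $\mathcal{O}(jD)|_D$. It defines a morphism $g\colon\overline C\to\mathbb{P}^1_Z$ with $g^{-1}(\infty)=jD$.

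The function $g$ is regular on the proper $Z$-scheme $W=(\overline C\setminus C)_{\mathrm{red}}$. So $h(g)$ vanishes on $W$ for some monic $h\in Z[T]$ of positive degree. Put $m=j\deg h$, and let $C'$ be the preimage of $\mathbb{P}^1_Z\setminus\{0\}$ under $h(g)$. Then $D\subset C'\subset C$, and $u=1/h(g)\colon C'\to\mathbb{A}^1_Z$ is proper with $u^{-1}(0)=mD$. As $C'$ is quasi-affine, $u$ is finite, and we write $C'=\Spec B$.

On each fiber over $\Spec Z$, the map $u$ is a finite map from a smooth curve to the affine line, hence flat. Since $B$ is flat over $Z$, the fiberwise criterion shows that $B$ is flat over $Z[u]$. Its rank is $m$ because $B/uB=Z[t]/t^m$.
\end{proof}

\subsection{The norm principle}

\begin{theorem}\label{norm}
Let $Z'$ be a commutative $Z$-algebra which is free of rank $\rho\geq1$. Let $\theta\in Z'$, and let $b\in Z$ be its trace. Put $S=Z\{c\}$ and $S'=S\otimes_ZZ'$, and let $\phi\colon Z\{t\}\to S$ be the $Z$-algebra map with $\phi(t)=b^2c$. Then for every $\alpha\in\ker\bigl(E(Z\{t\})\to E(Z)\bigr)$ there is a class
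\[\xi\in\ker\bigl(E(S')\to E(S'/bcS')\bigr)\]
such that $\phi_*\alpha=\tr(\xi)$.
\end{theorem}

It is important that the exponent of $b$ does not depend on $\alpha$.

\begin{proof}
Since $E$ commutes with filtered colimits, $\alpha$ lifts to $E(B)$ for some $B$, $u$, $m$ as in Lemma~\ref{curve}. We again call the lift $\alpha$. Let $\mu$ be given by Proposition~\ref{reciprocity} for the elements $1,t,\dots,t^{m-1}\in B$.

\emph{Step 1: distinguished polynomials.} Let $R$ be $S$ or $S'$. Call $P\in R[t]$ \emph{distinguished} if it is monic and congruent to a power of $t$ modulo $c$. Then $R[t]/P$ is henselian along $(t)$, so the map $Z[t]\to R[t]/P$ extends uniquely to $Z\{t\}$, and hence to $B$. In this way every $R[t]$-module killed by a distinguished polynomial is functorially a $B_R$-module.

For a square matrix $Q$ over $R[t]$ with distinguished determinant, put
\[[Q]=\langle\alpha,\operatorname{coker}Q\rangle\in E(R).\]
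This class is additive on products and on block triangular matrices. We have $[t]=0$ by the hypothesis on $\alpha$, and $[t-b^2c]=\phi_*\alpha$.

We claim that every distinguished $Q\in S'[t]$ satisfies
\begin{equation}\label{normformula}
\tr[Q]=[\Nm Q],
\end{equation}
where $\Nm\colon S'[t]\to S[t]$ is the norm. In a basis of $Z'$, multiplication by $Q$ is a matrix over $S[t]$ of the form $t^r\cdot1+Q_0$, where the entries of $Q_0$ lie in $cS[t]$ and have degree less than $r$. It suffices to show that $[Q]=[\det Q]$ for every matrix $Q$ of this form. We use induction on its size $n$. If $q$ is the upper left entry and $w$ is the rest of the first column, then
\[\begin{pmatrix}1&0\\-w&q\cdot1\end{pmatrix}Q=\begin{pmatrix}q&*\\0&Q_1\end{pmatrix},\]
where $Q_1$ is of the same form with $2r$ in place of $r$. Thus $(n-1)[q]+[Q]=[q]+[Q_1]$ and $q^{n-1}\det Q=q\det Q_1$. The claim follows.

\emph{Step 2: a family of divisors.} Put $r=m\mu$ and $k=\rho\mu+1$. Let $U=Z\{\tau,x_1,\dots,x_r\}$ and $\fu=(\tau,x_1,\dots,x_r)\subset U$. Consider the polynomials
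\[Q=t^r+\theta\sum_{l=1}^rx_lt^{r-l}\in(U\otimes_ZZ')[t],\qquad P=(t-\tau)\,t^{m-1}\Nm Q\in U[t].\]
Then $P$ is monic of degree $mk$, and
\begin{equation}\label{linear}
P\equiv t^{mk}+\sum_{l=1}^r\lambda_lt^{mk-l}\pmod{\fu^2},\qquad\lambda_1=bx_1-\tau,\quad\lambda_l=bx_l\ \ (l>1).
\end{equation}
As in Step 1, the ring $U[t]/P$ is a $B$-algebra. Write $u=\epsilon t^m$ with $\epsilon\in B^\times$. The elements $u^it^j$ with $0\leq i<k$ and $0\leq j<m$ form a basis of $U[t]/P$ over $U$, since they do so modulo $\fu$. So there is a unique relation
\begin{equation}\label{relation}
u^k+\sum_{i,j}h_{ij}u^it^j=0\quad\text{in }U[t]/P,
\end{equation}
and its coefficients $h_{ij}$ lie in $\fu$.

By \eqref{linear} and the equation $u^k=\epsilon^kt^{mk}$, we have
\[\sum_{i,j}h_{ij}u^it^j=\sum_{l=1}^r\lambda_l\,\epsilon^kt^{mk-l}\quad\text{in }\fu/\fu^2\otimes_ZZ[t]/t^{mk}.\]
The elements $u^it^j$ with $i\geq k-\mu$ form a $Z$-basis of the ideal $(t^{mk-r})\subset Z[t]/t^{mk}$. The elements $\epsilon^kt^{mk-l}$ with $1\leq l\leq r$ form another. Hence a matrix in $GL_r(Z)$ transforms the $r$ elements $h_{ij}$ with $i\geq k-\mu$ into elements $\Phi_1,\dots,\Phi_r\in U$ such that $\Phi_l\equiv\lambda_l\pmod{\fu^2}$.

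\emph{Step 3: solving the equations.} Consider the map $U\to Z\{c,y_1,\dots,y_r\}$ with $\tau\mapsto b^2c$ and $x_l\mapsto by_l$. It carries $\fu^2$ into $b^2(c,y_1,\dots,y_r)^2$. So it carries $\Phi_l$ to $b^2\Psi_l$, where
\[\Psi_1\equiv y_1-c,\qquad\Psi_l\equiv y_l\ \ (l>1)\pmod{(c,y_1,\dots,y_r)^2}.\]
The $\Psi_l$ are functions on an \'etale neighborhood of the zero section of $\mathbb{A}^{1+r}_Z$. Near that section, their common zero locus is \'etale over $\Spec Z[c]$. Since $(S,cS)$ is henselian, the equations $\Psi_l=0$ have a solution with $y_l\in cS$.

We obtain a map $U\to S$ which sends $\tau$ to $b^2c$, sends each $x_l$ into $bcS$, and kills every $h_{ij}$ with $i\geq k-\mu$. We keep the notation $P$, $Q$, $h_{ij}$ for the images under this map.

\emph{Step 4: conclusion.} Proposition~\ref{reciprocity} applies to $f=u^k+\sum h_{ij}u^it^j\in B_S$. By \eqref{relation} there is a surjection $B_S/f\to S[t]/P$. It is an isomorphism, since both sides are projective of rank $mk$ over $S$. Therefore
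\[[P]=\langle\alpha,B_S/f\rangle=\langle\alpha,B_S/u^k\rangle=[t^{mk}]=0.\]
On the other hand, $[P]=\phi_*\alpha+\tr[Q]$ by \eqref{normformula}. We take $\xi=-[Q]$. This class vanishes in $E(S'/bcS')$ because $Q\equiv t^r$ modulo $bc$.
\end{proof}

\section{The main rigidity result}

We now prove Theorems~\ref{thmA} and~\ref{thmC}. We treat finite algebras first, and then reduce to them by means of central polynomials.

\subsection{Finite algebras}

\begin{theorem}\label{finite}
Let $(Z,\fb)$ be a commutative henselian pair and $A$ a finite $Z$-algebra. Then $F(\fb A)=0$.
\end{theorem}

\begin{proof}
Choose generators $a_1=1,a_2,\dots,a_m$ of the $Z$-module $A$, and structure constants for them. Let $(Z_i,\fb_i)$ run through the henselizations of the finitely generated subrings of $Z$ containing these constants, taken along their intersections with $\fb$. Put $A_i=\sum_jZ_ia_j\subset A$. Then $\fb A$ is the filtered union of the $\fb_iA_i$. So we may assume that $Z$ is noetherian.

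Let $\mathcal{C}$ be the class of nonunital rings which occur as ideals $J$ of $A$ contained in $\fb A$, for some such $(Z,\fb,A)$ with $Z$ noetherian. We show that $F$ vanishes on $\mathcal{C}$. Suppose not. By Proposition~\ref{formal}(1), there is a least $d$ such that $F_d=\pi_dF$ is not identically zero on $\mathcal{C}$. By Proposition~\ref{formal}(3) and the choice of $d$, for ideals $J'\subset J\subset\fb A$ of $A$ the sequence
\begin{equation}\label{rightexact}
F_d(J')\to F_d(J)\to F_d(J/J')\to0
\end{equation}
is exact.

\emph{Step 1: reduction to a prime ring.} Choose $(Z,\fb,A,J)$ with $F_d(J)\neq0$. By noetherian induction, we may assume that for every proper quotient $\overline A$ of $A$, the functor $F_d$ vanishes on all ideals of $\overline A$ contained in $\fb\overline A$. By \eqref{rightexact}, we then have $F_d(J')\neq0$ for every nonzero ideal $J'\subset J$ of $A$.

The ring $A$ is prime. Indeed, suppose that $\fa\fa'=0$ for nonzero ideals $\fa,\fa'$. The ideals $J\cap\fa\cap\fa'\subset J\cap\fa\subset J$ give a filtration of $J$. Its graded pieces are a square-zero ring, an ideal of $A/\fa'$, and an ideal of $A/\fa$. Hence $F_d(J)=0$, a contradiction.

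We replace $Z$ by the center of $A$ and $\fb$ by its extension. Then $Z$ is a domain, $A$ is torsion-free, and $A\otimes_ZL_0$ is a central simple algebra over the fraction field $L_0$ of $Z$. In particular $J\cap Z\neq0$, and so $J\cap\fb\neq0$.

\emph{Step 2: splitting the algebra.} Choose a finite separable extension $L/L_0$ and an isomorphism $A\otimes_ZL\cong M_n(L)$. After scaling, a primitive element of $L$ has minimal polynomial in $Z[T]$. It then generates a subring $Z'\subset L$ which is finite free over $Z$ and spans $L$ over $L_0$.

Choose $\theta\in Z'$ with nonzero trace $b$. After multiplying $\theta$ by a suitable nonzero element of $Z$, we may assume that $b\in J\cap\fb$ and that
\[bA_{Z'}\subset M_n(Z'),\qquad bM_n(Z')\subset A_{Z'}\]
inside $M_n(L)$. By Step 1, we have $F_d(bA)\neq0$.

Let $S$ and $S'$ be as in Theorem~\ref{norm}, and put $\fc=bcS'$. The pair $(S',\fc)$ is henselian. Since $S$ is flat over $Z$, the inclusions above give
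\[(\fc A_{S'})^3\subset M_n(\fc^2)\subset\fc A_{S'}.\]
By Proposition~\ref{formal} and Theorem~\ref{CMM}, we get
\[F(\fc A_{S'})\simeq F(M_n(\fc^2))\simeq F(\fc^2)=0.\]
By Example~\ref{examples}(2) and Proposition~\ref{formal}(2), it follows that $E(S')\to E(S'/\fc)$ is an isomorphism.

\emph{Step 3: applying the norm principle.} By Step 2, the class $\xi$ in Theorem~\ref{norm} is always zero. The groups $F_d(tA_{Z\{t\}})$ and $F_d(cA_S)$ are the kernels of the split surjections $E(Z\{t\})\to E(Z)$ and $E(S)\to E(Z)$. So the map
\[\phi_*\colon F_d(tA_{Z\{t\}})\to F_d(cA_S)\]
is zero. Since $(Z,bZ)$ is henselian, there is a $Z$-algebra map $S\to Z$ with $c\mapsto b$. Composing with it, we find that the map $F_d(tA_{Z\{t\}})\to F_d(bA)$ induced by $t\mapsto b^3$ is zero.

But this map factors as
\[F_d(tA_{Z\{t\}})\to F_d(b^3A)\to F_d(bA).\]
The first arrow is surjective by \eqref{rightexact} for the noetherian henselian pair $(Z\{t\},(t))$, because $tA_{Z\{t\}}\to b^3A$ is surjective. The second is an isomorphism by Proposition~\ref{formal}(4). Hence $F_d(bA)=0$, a contradiction.
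\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmC}]
Since $\knf/p$ commutes with filtered colimits, we may assume that $A$ is finite over $R$. Now combine Theorem~\ref{finite} with Example~\ref{examples}(2), Lemma~\ref{weak}(2), and Proposition~\ref{formal}(2).
\end{proof}

\subsection{Proof of the main result}
We call a central element $b$ of a ring $A$ \emph{finite} if $bA$ is contained in a finitely generated submodule of $A$ over the center. This property passes to quotients of $A$.

\begin{lemma}\label{finiteelement}
If $b$ is a finite central element of $A$ and $bA$ is weakly henselian, then $F(bA)=0$.
\end{lemma}
\begin{proof}
Let $Z$ be the center of $A$, and suppose that $bA\subset\sum_{i=1}^mZa_i$. Then $A'=Z+\sum_iZba_i$ is a subring of $A$ which is finite over $Z$ and contains $b^2A$. The ring $b^3A'$ is an ideal of $b^2A$, which is an ideal of $bA$. So $b^3A'$ is weakly henselian. By Lemma~\ref{center}, the center of $A'$ is henselian along $(b^3)$. Thus $F(b^3A')=0$ by Theorem~\ref{finite}. Since $(bA)^5\subset b^3A'\subset bA$, we conclude by Proposition~\ref{formal}(4).
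\end{proof}

We need three facts from ring theory; see \cite[Ch.~1]{Rowen} or \cite[Ch.~13]{MR} for the first two and \cite[\S10]{Lam} for the third.
\begin{enumerate}
\item (Posner) If $A$ is PI and $\fp$ is a prime ideal, then inverting the nonzero central elements of $A/\fp$ gives a central simple algebra. Its degree is bounded in terms of the identity. We call it the \emph{degree of $\fp$}.
\item (Razmyslov) For each $n\geq1$ there is a multilinear polynomial $g_n(x_1,\dots,x_{n^2},y)$ over $\Z$, where $y$ is a further tuple of variables, with the following properties. It is alternating in the $x_i$. For every field $k$, its values on $M_n(k)$ are scalars and are not all zero.
\item The intersection of the prime ideals of a ring is locally nilpotent.
\end{enumerate}
Since an alternating multilinear function of $n^2+1$ matrices of size $n$ vanishes, $M_n(k)$ also satisfies the identity
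\begin{equation}\label{cramer}
g_n(x_1,\dots,x_{n^2},y)\,z=\sum_{i=1}^{n^2}g_n(x_1,\dots,x_{i-1},z,x_{i+1},\dots,x_{n^2},y)\,x_i.
\end{equation}

\begin{theorem}\label{main}
If $I$ is a weakly henselian nonunital ring which is PI, then $F(I)=0$.
\end{theorem}
\begin{proof}
Put $A=I^+$. This ring is PI, as one sees by substituting commutators into an identity of $I$. Let $n$ be the largest degree of a prime of $A$ not containing $I$, with $n=0$ if there is no such prime. We use induction on $n$.

The intersection of $I$ with all primes of $A$ is locally nilpotent. By Proposition~\ref{formal} we may divide by it. If $n=0$, we then have $I=0$. Otherwise $I$ embeds, as a nonunital ring, in a product of rings $M_n(k)$ with $k$ a field. So the values of $g_n$ on $I$ are central in $A$, and \eqref{cramer} holds in $I$. It follows that every value $b=g_n(x_1,\dots,x_{n^2},y)$ of $g_n$ on $I$ is a finite central element of $A$: the ideal $bA$ lies in the span of $b,x_1,\dots,x_{n^2}$ over the center.

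Let $\fa\subset I$ be the ideal generated by these values. It is a filtered union of ideals $b_1A+\dots+b_jA$. Such an ideal has a finite filtration whose graded pieces are generated by a finite central element in a quotient of $A$. These pieces are weakly henselian by Lemma~\ref{weak}(1). By Lemma~\ref{finiteelement} and Proposition~\ref{formal}, we get $F(\fa)=0$.

Finally, let $\fp$ be a prime of $A$ which contains $\fa$ but not $I$. The image of $I$ is a nonzero ideal of $A/\fp$, so it spans the associated central simple algebra over its center. Hence $g_n$ vanishes identically on that algebra, and $\fp$ has degree less than $n$. By induction $F(I/\fa)=0$, and therefore $F(I)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
By Lemma~\ref{weak}(2) and Proposition~\ref{formal}(2), the ring $I$ is weakly henselian and $\knf(A,I)/p\simeq F(I)$. Now apply Theorem~\ref{main}.
\end{proof}

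\section{Continuity and equivariant $K$-theory}

In this section we derive the consequences announced in the introduction.

\subsection{Continuity and comparison with $\TC$}

\begin{proof}[Proof of Theorem~\ref{thmD}]
By Theorem~\ref{thmC}, we have $\knf(A)/p\simeq\knf(A/I^sA)/p$ for all $s\geq1$. So it suffices to prove continuity for $\TC/p$. By \cite[Rem.~2.8]{CMM}, it is enough to treat $\THH/p$. The case $A=R$ is \cite[Prop.~5.4]{CMM}, which rests on \cite{DM}.

The base change of the connective $\THH(R)$-module $\THH(A)$ along $\THH(R)\to R$ is the derived Hochschild homology of $A$ over $R$. Its homotopy groups are finite $R$-modules. Attaching cells inductively, we see that $\THH(A)$ is an almost perfect $\THH(R)$-module. Tensoring with it therefore commutes with limits of towers of connective modules, and we obtain
\[\THH(A)/p\simeq\varprojlim_s\THH(A\otimes^{\mathbb{L}}_RR/I^s)/p.\]
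By the Artin--Rees lemma, the map of towers $\{A\otimes^{\mathbb{L}}_RR/I^s\}\to\{A/I^sA\}$ is a pro-isomorphism on each homotopy group. For connective spectra this property is preserved by smash powers and geometric realizations, hence by $\THH$. The result follows.
\end{proof}

\begin{corollary}
Let $R$ be a commutative strictly henselian local ring of residue characteristic $p$, and let $A$ be a finite $R$-algebra. Then $K(A)\to\TC(A)$ is a $p$-adic equivalence.
\end{corollary}
\begin{proof}
By Theorems~\ref{thmC} and~\ref{DGM}, we may replace $A$ by its quotient by the Jacobson radical. This is a product of matrix algebras over separably closed fields of characteristic $p$. For such fields the assertion is \cite[Thm.~6.1]{CMM}.
\end{proof}

\subsection{Equivariant rigidity}

\begin{proof}[Proof of Theorem~\ref{thmE}]
The pair $(R^G,I^G)$ is henselian, because the roots provided by Hensel's lemma are unique and hence invariant. Each $x\in R$ is a root of $\prod_{g\in G}(T-gx)$. It follows that $R\rtimes G$ is a filtered union of finite $R^G$-algebras, and that $I/I^GR$ is a nil ideal. By Theorem~\ref{thmC} we may replace $R$ by $R/I^GR$. Then the ideal $I\rtimes G$ is locally nilpotent, and Example~\ref{examples}(1) and Proposition~\ref{formal} apply.
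\end{proof}

\begin{corollary}\label{reductive}
Let $G$ be a linearly reductive group over a field $k$, acting rationally on a commutative $k$-algebra $B$. Suppose that $R=B^G$ is noetherian, that $B$ is of finite type over $R$, and that $(R,I)$ is a henselian pair. If $n$ is invertible in $k$, then $K^G(B)/n\simeq K^G(B/IB)/n$, where $K^G$ is the connective $K$-theory of equivariant vector bundles.
\end{corollary}
\begin{proof}
Exact sequences of equivariant vector bundles on $\Spec B$ split, and each such bundle is a summand of $B\otimes_kV$ for a finite-dimensional representation $V$. Hence $K^G(B)$ is a filtered colimit of the spectra $K(A_V)$, where $A_V=(B\otimes_k\End V)^G$. This $R$-algebra is finite by Hilbert's theorem on covariants. By exactness of invariants, the corresponding algebra for $B/IB$ is $A_V/IA_V$. Now apply Theorem~\ref{thmC}.
\end{proof}

\section{Failure of rigidity without a polynomial identity}\label{sec:counter}

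Here we prove Theorem~\ref{thmB}. The idea is to compare two rates of growth. Lifting an idempotent matrix of size $O(n)$ requires a field extension of degree $\exp(O(n\log n))$. On the other hand, a single formula in $n\times n$ matrices can define a class in $K_2$ which becomes divisible by $\ell$ only in extensions of degree at least $\ell^{n(n-1)/2}$. The class we use is the $K$-theoretic form of the symplectic structure on representations of a surface group, cf.~\cite{Goldman,FG}. We compute what we need about it directly.

\subsection{A class which is hard to divide}
Let $A$ be a ring with units $g_1,h_1,g_2,h_2,g_3,h_3$ such that $\prod_i[g_i,h_i]=1$. Choose lifts $\tilde g_i$ and $\tilde h_i$ in the Steinberg group of the matrices $\diag(g_i,g_i^{-1},1)$ and $\diag(h_i,1,h_i^{-1})$. Then
\[z=[\tilde g_1,\tilde h_1][\tilde g_2,\tilde h_2][\tilde g_3,\tilde h_3]\in K_2(A)\]
is independent of the lifts and natural in $A$.

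For $n\geq2$, let $X_n$ be the fiber over $1$ of the morphism $\prod_i[g_i,h_i]\colon GL_n^6\to SL_n$ of $\Z$-schemes. For commutative $S$, every point of $X_n(S)$ defines a class $z\in K_2(M_n(S))=K_2(S)$. Let $N$ be the nilpotent Jordan block of size $n$, and let $o\in X_n(\Z)$ be the point
\[g_1=h_1=h_2=h_3=1,\qquad g_2=1+N,\qquad g_3=1+N^{T}.\]

The scheme $X_n$ is smooth over $\Z$ along $o$. Indeed, over any field, the image of the differential of $\prod_i[g_i,h_i]$ at $o$ contains the images of $\mathrm{Ad}(g_2)-1$ and $\mathrm{Ad}(g_3)-1$. The orthogonal of their sum under the trace form is the common centralizer of $N$ and $N^T$, which consists of scalars. So the differential maps onto $\mathfrak{sl}_n$.

Let $k_n$ be the fraction field of the local ring of $X_{n,\Q}$ at $o$, and let $z_n\in K_2(k_n)$ be the tautological class.

\begin{proposition}\label{degree}
Let $\ell$ be a prime and $L/k_n$ a finite extension. If $z_n$ is divisible by $\ell$ in $K_2(L)$, then $[L:k_n]\geq\ell^{n(n-1)/2}$.
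\end{proposition}
\begin{proof}
For commutative local rings $S$ there is a natural homomorphism $\dlog\colon K_2(S)\to\Omega^2_S$. It sends the Dennis--Stein symbol $\langle a,b\rangle$ to $-(1-ab)^{-1}da\wedge db$, and it is defined using the presentations in \cite[III.5.11.1, III.6.1]{KBook}.

Let $\Lambda$ be the local ring of $X_n$ at the point $o\in X_n(\F_\ell)$. The rings $\Lambda$ and $\Lambda/\ell$ are regular, and the fraction field of $\Lambda$ is $k_n$. Let $\kappa$ be the fraction field of $\Lambda/\ell$, and put $\omega=\dlog z\in\Omega^2_{\Lambda/\ell}$.

We first show that $\omega$ has rank at least $n(n-1)$ as an alternating form over $\kappa$. By semicontinuity it suffices to show this at the closed point. Let $i\neq j$ and $i'\neq j'$. Consider the point of $X_n$ over $\F_\ell[s,t]/(s,t)^2$ obtained from $o$ by setting $g_1=1+se_{ij}$ and $h_1=1+te_{i'j'}$. At this point $z$ is the commutator $[x_{ij}(s),x_{i'j'}(t)]$ of Steinberg generators. Since $st=0$, the Steinberg relations show that it is trivial unless $(i',j')=(j,i)$. In that case it is $\langle s,t\rangle^{\pm1}$, whose image under $\dlog$ is $\pm ds\wedge dt$. So $\omega$ pairs the $n(n-1)$ off-diagonal directions of $g_1$ perfectly with those of $h_1$.

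Now extend the discrete valuation ring $\Lambda_{(\ell)}$ to a discrete valuation ring $W$ of $L$. Its residue field $\kappa'$ satisfies $[\kappa':\kappa]\leq[L:k_n]$. A uniformizer gives a specialization homomorphism $K_2(L)\to K_2(\kappa')$, which is the reduction map on classes coming from $K_2(W)$. So $z$ is divisible by $\ell$ in $K_2(\kappa')$, and $\omega$ vanishes in $\Omega^2_{\kappa'}$.

Let $V$ be the kernel of $\Omega^1_\kappa\otimes_\kappa\kappa'\to\Omega^1_{\kappa'}$. Then $\omega$ lies in the ideal of the exterior algebra generated by $V$, so its rank is at most $2\dim V$. Factor $\kappa'/\kappa$ into a separable extension followed by purely inseparable extensions of degree $\ell$. The first step is injective on differentials, and each of the others has a kernel of dimension at most one. Hence $[\kappa':\kappa]\geq\ell^{\dim V}\geq\ell^{n(n-1)/2}$.
\end{proof}

\subsection{The henselian pair}
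Let $\mathcal{O}_n$ be the completed local ring of $X_{n,\Q}$ at $o$, with maximal ideal $\mathfrak{m}_n$. It is a power series ring over $\Q$, and its fraction field contains $k_n$. For a matrix $a$ over $\mathcal{O}_n$, let $k_n(a)$ be the extension of $k_n$ generated by its entries.

\begin{cons}
Let $A_0$ be the set of sequences $(a_n)\in\prod_{n\geq2}M_n(\mathcal{O}_n)$ such that each $k_n(a_n)$ is finite over $k_n$ and
\[\log[k_n(a_n):k_n]=o(n^2)\quad\text{as }n\to\infty.\]
The degree of a compositum is at most the product of the degrees, so $A_0$ is a $\Q$-algebra. Put $I=A_0\cap\prod_nM_n(\mathfrak{m}_n)$. Then $\bigcap_jI^j=0$, and the quotient map $A_0\to A_0/I=\prod_nM_n(\Q)$ has a section given by the constant matrices.
\end{cons}

\begin{lemma}\label{ishens}
The pairs $(A_0,I)$ and $(\Q\ltimes I,I)$ are henselian.
\end{lemma}
\begin{proof}
Inverting a matrix does not enlarge the field generated by its entries, so $I$ is radical. Let $e=(e_n)\in M_r(A_0)$ with $e^2-e\in M_r(I)$. The characteristic polynomial of $e_n\in M_{rn}(\mathcal{O}_n)$ factors over $\mathcal{O}_n$ as $\chi_0\chi_1$, where $\chi_0$ and $\chi_1$ are monic and reduce to powers of $T$ and of $T-1$ respectively.

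Let $\psi\in\mathcal{O}_n[T]$ be the unique polynomial of degree less than $rn$ with $\psi\equiv0\pmod{\chi_0}$ and $\psi\equiv1\pmod{\chi_1}$. Then $e'_n=\psi(e_n)$ is an idempotent which commutes with $e_n$ and is congruent to it modulo $\mathfrak{m}_n$. The coefficients of $\psi$ lie in the splitting field of $\chi_0\chi_1$ over $k_n(e_n)$, which has degree at most $(rn)!$. Since $\log(rn)!=o(n^2)$, the sequence $e'=(e'_n)$ lies in $M_r(A_0)$. If $e$ has entries in $\Q\ltimes I$, then so does $e'$, because $e'-e\in M_r(I)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
The tautological matrices over the rings $\mathcal{O}_n$ define units $g_i,h_i\in A_0$ with $\prod_i[g_i,h_i]=1$, and hence a class $z\in K_2(A_0)$. It vanishes in $K_2(A_0/I)$, because the $h_i$ reduce to $1$.

Suppose that $z$ is divisible by a prime $\ell$. Then this already holds in $K_2$ of a finitely generated subring containing the $g_i^{\pm1}$ and $h_i^{\pm1}$. That subring maps to $M_n(L_n)$ for finite extensions $L_n/k_n$ with $\log[L_n:k_n]=o(n^2)$. So $z_n$ is divisible by $\ell$ in $K_2(L_n)$ for every $n$. This contradicts Proposition~\ref{degree} for large $n$.

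Thus $\pi_2(K(A_0,I)/\ell)\neq0$. Since $\TC/\ell$ vanishes on $\Q$-algebras, Proposition~\ref{formal}(2) gives
\[K(A_0,I)/\ell\simeq K(\Q\ltimes I,I)/\ell.\]
The right-hand side is a direct summand of $K(\Q\ltimes I)/\ell$. By Lemma~\ref{ishens}, the ring $A=\Q\ltimes I$ has the required properties.
\end{proof}

\begin{remark}
The example satisfies more than Definition~\ref{def:hens} demands. The idempotent $e'$ commutes with every matrix that commutes with $e$. Moreover, by Cramer's rule, each linear equation $x=a+\sum_ib_ixc_i$ with $a,c_i\in A_0$ and $b_i\in I$ has a unique solution in $A_0$.

The argument does not reach complete rings. For a general system of noncommutative polynomial equations in $n\times n$ matrices, B\'ezout's theorem only bounds the degree of a solution by $\exp(O(n^2))$. This is of the same order as the lower bound in Proposition~\ref{degree}.
\end{remark}

\begin{thebibliography}{99}

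\bibitem{Azumaya} G.~Azumaya. On maximally central algebras. \emph{Nagoya Math. J.}, 2:119--150, 1951.

\bibitem{Bass} H.~Bass. \emph{Algebraic $K$-theory}. W. A. Benjamin, New York, 1968.

\bibitem{BGT} A.~J. Blumberg, D.~Gepner, and G.~Tabuada. Uniqueness of the multiplicative cyclotomic trace. \emph{Adv. Math.}, 260:191--232, 2014.

\bibitem{BM} A.~J. Blumberg and M.~A. Mandell. Localization theorems in topological Hochschild homology and topological cyclic homology. \emph{Geom. Topol.}, 16:1053--1120, 2012.

\bibitem{BLR} S.~Bosch, W.~L\"utkebohmert, and M.~Raynaud. \emph{N\'eron models}. Springer, 1990.

\bibitem{CMM} D.~Clausen, A.~Mathew, and M.~Morrow. $K$-theory and topological cyclic homology of henselian pairs. \emph{J. Amer. Math. Soc.}, 34:411--473, 2021.

\bibitem{DGM} B.~I. Dundas, T.~G. Goodwillie, and R.~McCarthy. \emph{The local structure of algebraic $K$-theory}. Springer, 2013.

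\bibitem{DM} B.~I. Dundas and M.~Morrow. Finite generation and continuity of topological Hochschild and cyclic homology. \emph{Ann. Sci. \'Ec. Norm. Sup\'er. (4)}, 50:201--238, 2017.

\bibitem{FG} V.~Fock and A.~Goncharov. Moduli spaces of local systems and higher Teichm\"uller theory. \emph{Publ. Math. Inst. Hautes \'Etudes Sci.}, 103:1--211, 2006.

\bibitem{Gabber} O.~Gabber. $K$-theory of Henselian local rings and Henselian pairs. \emph{Contemp. Math.}, 126:59--70, 1992.

\bibitem{GT} H.~A. Gillet and R.~W. Thomason. The $K$-theory of strict Hensel local rings and a theorem of Suslin. \emph{J. Pure Appl. Algebra}, 34:241--254, 1984.

\bibitem{Goldman} W.~M. Goldman. The symplectic nature of fundamental groups of surfaces. \emph{Adv. Math.}, 54:200--225, 1984.

\bibitem{Hazrat} R.~Hazrat. $SK_1$ of Azumaya algebras over Hensel pairs. \emph{Math. Z.}, 264:295--299, 2010.

\bibitem{HM} L.~Hesselholt and I.~Madsen. On the $K$-theory of finite algebras over Witt vectors of perfect fields. \emph{Topology}, 36:29--101, 1997.

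\bibitem{KSY} B.~Kahn, S.~Saito, and T.~Yamazaki. Reciprocity sheaves. \emph{Compos. Math.}, 152:1851--1898, 2016.

\bibitem{Lam} T.~Y. Lam. \emph{A first course in noncommutative rings}. Springer, second edition, 2001.

\bibitem{LT} M.~Land and G.~Tamme. On the $K$-theory of pullbacks. \emph{Ann. of Math. (2)}, 190:877--930, 2019.

\bibitem{Matsukawa} H.~Matsukawa. Twisted $K$-theory and reduced norms over global and higher local fields. arXiv:2611.29825, 2026.

\bibitem{MR} J.~C. McConnell and J.~C. Robson. \emph{Noncommutative Noetherian rings}. Amer. Math. Soc., revised edition, 2001.

\bibitem{NR} N.~Naumann and C.~Ravi. Rigidity in equivariant algebraic $K$-theory. \emph{Ann. $K$-Theory}, 5:141--158, 2020.

\bibitem{Quillen} D.~Quillen. Projective modules over polynomial rings. \emph{Invent. Math.}, 36:167--171, 1976.

\bibitem{Rowen} L.~H. Rowen. \emph{Polynomial identities in ring theory}. Academic Press, 1980.

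\bibitem{Stacks} The Stacks Project Authors. \emph{Stacks Project}. \url{https://stacks.math.columbia.edu}.

\bibitem{Suslin1} A.~A. Suslin. On the $K$-theory of algebraically closed fields. \emph{Invent. Math.}, 73:241--245, 1983.

\bibitem{Suslin2} A.~A. Suslin. On the $K$-theory of local fields. \emph{J. Pure Appl. Algebra}, 34:301--318, 1984.

\bibitem{SY} A.~A. Suslin and A.~V. Yufryakov. The $K$-theory of local division algebras. \emph{Soviet Math. Dokl.}, 33:794--798, 1986.

\bibitem{TT} R.~W. Thomason and T.~Trobaugh. Higher algebraic $K$-theory of schemes and of derived categories. In \emph{The Grothendieck Festschrift, Vol.~III}, pages 247--435. Birkh\"auser, 1990.

\bibitem{Weibel} C.~A. Weibel. Mayer--Vietoris sequences and module structures on $NK_*$. In \emph{Algebraic $K$-theory, Evanston 1980}, Lecture Notes in Math. 854, pages 466--493. Springer, 1981.

\bibitem{KBook} C.~A. Weibel. \emph{The $K$-book}. Amer. Math. Soc., 2013.

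\end{thebibliography}

\end{document}
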